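\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sph}{{\mathbb S}^2}
\newcommand{\trs}{{\mathbb T}^2}
\newcommand{\kk}{{\mathbb K}^2}
\newcommand{\rp}{{\mathbb R}{\mathbb P}^2}
\newcommand{\li}{{\mathbb L}}
\newcommand{\fib}{{\mathbb F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Approximating curves on geometrically rational surfaces]{Approximating curves on geometrically rational real surfaces}
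\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which simple closed curves on a geometrically rational real surface are limits of rational curves without real singular points. This settles a conjecture of Koll\'ar and Mangolte, who treated the surfaces that are rational over $\R$. The result follows from an h-principle for curves of any genus. For rational surfaces, we also complete their classification of smooth rational curves by topological type and self-intersection number.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective real variety. If $X$ is rational over $\R$, then morphisms $\p^1\to X$ are dense among the $C^\infty$ loops in $X(\R)$, by Bochnak and Kucharz \cite{BK}. Benoist and Wittenberg \cite{BW} extended this to several classes of non-rational varieties. A recent preprint of Wu \cite{Wu}, building on \cite{Gou, DGX}, covers all rationally connected varieties.

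On a surface, the image of an approximating map may have isolated real points, far from the loop, where two conjugate branches cross. Such crossings survive small perturbations, and the above theorems do not control them. Thus the following problem of Koll\'ar and Mangolte \cite{KM} remains.

\begin{ques}
Let $S$ be a geometrically rational real surface. Which simple closed curves $L\subset S(\R)$ are $C^\infty$ limits of rational curves that have no real singular points?
\end{ques}

\begin{defn}
Throughout, $S$ is a smooth, projective surface over $\R$ such that $S_{\C}$ is rational and $S(\R)\neq\emptyset$. Complex conjugation is denoted by $\sigma$; the words {\it invariant} and {\it equivariant} refer to it. Picard numbers are taken over $\R$. We set
$$
U=U(S):=S(\C)\setminus S(\R).
$$
A real curve $C\subset S$ is {\it real-smooth} if none of its singular points is real. A real node is a {\it crunode} if its branches are real and an {\it acnode} if they are conjugate.

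We call $S$ {\it special} if it is obtained from a Del Pezzo surface of degree 2 and Picard number 1 by a sequence, possibly empty, of blow-ups of conjugate pairs of non-real points. In this case $S(\R)$ consists of 4 spheres.
\end{defn}

When $S$ is rational over $\R$, the only curves that cannot be approximated are the null-homotopic ones on a torus \cite[Thm.3]{KM}. The proof uses the density of birational automorphisms in the diffeomorphism group of $S(\R)$, which fails for geometrically rational surfaces in general. In \cite[Sec.5]{KM} a parity obstruction is found on Del Pezzo surfaces of degree 2 and Picard number 1, and it is conjectured that these surfaces and the tori are the only exceptions. Blowing up non-real points does not affect the problem, so all special surfaces must be excluded. With this understanding, the conjecture is true.

\begin{thm}\label{main}
Let $S$ be a smooth, projective, geometrically rational real surface and $L\subset S(\R)$ a smooth, connected, simple closed curve. The following are equivalent.
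\begin{enumerate}
\item $L$ is a $C^\infty$ limit of the real loci of real-smooth rational curves on $S$.
\item $L$ is isotopic to the real locus of a real-smooth rational curve on $S$.
\item $S$ is not special, and $(S(\R),L)$ is not a torus with a null-homotopic curve.
\end{enumerate}
\end{thm}

The answer is no longer determined by the topology of $(S(\R),L)$, since there are conic bundles whose real locus also consists of 4 spheres.

The method applies to immersed curves of any genus, and it shows exactly how many isolated real nodes can occur.

\begin{notation}\label{w.not}
Let $B$ be a smooth, projective, geometrically connected real curve of genus $g$ whose real locus has $s\geq 1$ components. It is {\it dividing} if $B(\C)\setminus B(\R)$ is disconnected. In that case we orient $B(\R)$ as the boundary of one of the two halves; otherwise we orient it arbitrarily.

Let $f\colon B(\R)\to S(\R)$ be an immersion. If $S(\R)\sim\R^2/\Z^2$, let $w(f)\in\Z$ be the sum of the rotation numbers of the $s$ components with respect to a constant framing. If $S$ is special, the tangent lift of each component has a class in the fundamental group $\Z/2$ of the unit tangent bundle of a sphere; let $w(f)\in\Z/2$ be the sum of these classes. In both cases an embedded circle contributes $\pm1$ if it is null-homotopic and $0$ otherwise.

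We say that a morphism $\phi\colon B\to S$ has {\it acnodes exactly at} $x_1,\dots,x_n$ if $\phi^{-1}(S(\R))\setminus B(\R)$ consists of $n$ conjugate pairs, the $j$th pair maps to $x_j$, and $\phi$ is transversal to $S(\R)$ at these points.
\end{notation}

\begin{thm}\label{genus}
Let $f\colon B(\R)\to S(\R)$ be an immersion and $x_1,\dots,x_n\in S(\R)$ distinct points outside its image, $n\geq 0$. Then $f$ is a $C^\infty$ limit of morphisms $B\to S$ with acnodes exactly at $x_1,\dots,x_n$ if and only if the following hold.
\begin{enumerate}
\item If $S$ is special or $S(\R)$ is a torus, then $n\equiv w(f)+g+1-s \pmod 2$.
\item If $S(\R)$ is a torus and $B$ is dividing, then $n\geq |w(f)|$.
\end{enumerate}
In particular, on all other surfaces there is no condition.
\end{thm}

The necessity of these conditions is elementary. The first generalizes the parity arguments of \cite{KM}, and the second is akin to Viro's formula for the Whitney number of a plane curve \cite{Vir}. Sufficiency comes from two results. One says that every obstruction is topological, and the other computes the group in which the obstruction lies.

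\begin{thm}\label{hprinc}
Let $u\colon B(\C)\to S(\C)$ be a continuous, equivariant map such that $Z:=u^{-1}(S(\R))$ is the union of $B(\R)$ and a finite set. Assume that $u$ is holomorphic near an invariant compact set $K\supset Z$. Then there are real morphisms $\phi_\nu\colon B\to S$ that converge to $u$ uniformly on a neighborhood of $K$ and satisfy
$$
\phi_\nu^{-1}(S(\R))=Z.
$$
They can be chosen to agree with $u$ to any given order at finitely many given points of $K$.
\end{thm}

\begin{thm}\label{pi1}
The group $\pi_1(U)$ is $\Z$ if $S(\R)$ is a torus, $\Z/2$ if $S$ is special and trivial otherwise. It is generated by a meridian of any component of $S(\R)$.
\end{thm}

Theorem \ref{hprinc} has an analytic and a geometric part. Section \ref{sec.runge} proves a Runge theorem for maps that are required to stay in an open set covered by very free rational curves. Section \ref{sec.curves} shows that $U$ is such a set. Theorem \ref{pi1} is proved in Section \ref{sec.top}.

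For surfaces that are rational over $\R$, the main theorem of \cite{KM} comes with a refinement: a table of the topological types of $(S(\R),C(\R))$, where $C$ is a smooth rational curve with $(C^2)\geq -2$. The range $(C^2)\leq -3$ was left open. By \cite[Secs.1 and 3]{KM}, every possible type appears in that table with $(C^2)\geq0$, except for the three series below.

We use the notation of \cite{KM}. Thus $(\rp,\li)$ is the projective plane with a line, $(\kk,\fib)$ is the Klein bottle with a fiber of its circle bundle structure, and $\#g\trs$ adds $g$ handles away from the curve. In the third series the curve has $r$ cross-caps on one side and $g$ handles on the other.

\begin{thm}\label{selfint}
Let $g,r\geq 1$. A pair in the following table is diffeomorphic to $(S(\R),C(\R))$, for some $S$ that is rational over $\R$ and some smooth rational curve $C\subset S$ with $(C^2)=e$, if and only if $e\leq e_{\max}$ and $e\equiv e_{\max}\pmod 2$.
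$$
\begin{array}{cl}
e_{\max} & \mbox{topological type}\\
1-2g & (\rp,\li)\# g\trs\\
-2g & (\kk,\fib)\# g\trs\\
4-8g & r\rp\#(\sph,\li)\# g\trs
\end{array}
$$
\end{thm}

The examples for the first two lines are in \cite{KM}. We supply the upper bounds and the extremal curves for the third line.

We rely on Comessatti's classification \cite{Com}; see also \cite{Kol97} and \cite[3.6.1]{DK}.

\begin{thm}[Comessatti]\label{comes}
The surface $S$ is obtained, by successively blowing up real points and conjugate pairs, from one of the following.
\begin{enumerate}
\item $\p^2$, or the quadric whose real locus is $\sph$.
\item A conic bundle $p\colon S\to\p^1$ of Picard number 2. Its singular fibers are real and consist of two conjugate lines. Its real locus is a union of spheres if there are singular fibers, and a torus or a Klein bottle otherwise.
\item A Del Pezzo surface of Picard number 1 and degree 2, whose real locus is 4 spheres.
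\item A Del Pezzo surface of Picard number 1 and degree 1, whose real locus is 4 spheres and one $\rp$.\qed
\end{enumerate}
\end{thm}

\section{Runge approximation inside an open set}\label{sec.runge}

\begin{say}[Free curves]\label{free}
In this section and the next, rational curves need not be defined over $\R$. A nonconstant map $f\colon\p^1_{\C}\to X_{\C}$ to a smooth, projective variety is {\it free} if $f^*T_X$ is globally generated and {\it very free} if $f^*T_X$ is ample. Both are open conditions. We use the following facts from \cite[II.3 and II.7.6]{Kol96}.
\begin{enumerate}
\item If $f$ is very free, then $\operatorname{Hom}(\p^1,X)$ is smooth at $f$ and evaluation at $(0,\infty)$ is a submersion to $X\times X$ there. If $\dim X\geq2$, a general deformation of $f$ that fixes $f(0)$ avoids any given finite set not containing $f(0)$.
\item On a surface, the images of the non-free maps lie in a countable union of curves. So do the images of the maps that pass through a given point and are not very free.
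\item Two free curves glued at one point can be deformed to a map from $\p^1$.
\end{enumerate}
\end{say}

For $V=X(\C)$ the next result is contained in \cite[Thm.1]{Wu}. What we need is the control of the image in (3). As in \cite{Gou,DGX,Wu}, rational curves are inserted where the given map is not holomorphic. We insert them along circles, using the substitution $z^\nu$ familiar from approximate Riemann--Hilbert problems \cite{FG}.

\begin{prop}\label{runge}
Let $X$ be a smooth, projective real variety and $V\subset X(\C)$ an invariant open set, every point of which lies on a very free curve contained in $V$. Let $B$ be a smooth, projective, connected curve over $\R$, not necessarily geometrically connected. Let $K\subset B(\C)$ be an invariant compact set whose interior $K^\circ$ contains $B(\R)$, and $D$ an invariant effective divisor supported in $K^\circ$.

Let $u\colon B(\C)\to X(\C)$ be continuous, equivariant and holomorphic near $K$, with $u(B(\C)\setminus K^\circ)\subset V$. Then there are real morphisms $\phi\colon B\to X$ such that
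\begin{enumerate}
\item $\phi$ is arbitrarily close to $u$ on $K$,
\item $\phi|_D=u|_D$ and
\item $\phi(B(\C)\setminus K^\circ)\subset V$.
\end{enumerate}
\end{prop}

\begin{proof}
By GAGA it is enough to find an equivariant holomorphic $\phi$. We may assume that $K\neq B(\C)$. We may also enlarge $K$ slightly to a subsurface with smooth boundary, since on the added part (3) follows from (1). Set $d=\dim X$.

\medskip
{\it Step 1: Lifting to $\C^m$.} Embed $X\subset\p^N$ and use Jouanolou's device: the real variety
$$
Y:=\{(x,\ell)\in X\times\check\p^N:\ \ell(x)\neq0\}
$$
is smooth and affine, and $Y\to X$ is a bundle of affine spaces. By Cartan's Theorem B, $u$ lifts holomorphically to $Y$ over a Stein neighborhood of $K$. Extend the lift using a partition of unity and take the midpoint with its conjugate. We get a continuous, equivariant lift $\tilde u\colon B(\C)\to Y(\C)$ that is holomorphic near $K$.

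Embed $Y$ as a closed real subvariety of $\mathbb A^m$. A real algebraic complement of $T_Y\subset\cO_Y^m$ gives an equivariant holomorphic retraction from an invariant neighborhood $O\subset\C^m$ onto $Y(\C)$. Composing with $Y\to X$, we get an equivariant holomorphic submersion $q\colon O\to X(\C)$ such that $q\circ\tilde u=u$.

\medskip
{\it Step 2: A holomorphic map outside small discs.} By (\ref{free}.1), every point of $V$ has a coordinate neighborhood $W$ for which there are a coordinate ball $W'$ and a holomorphic map
$$
\Phi\colon W\times W'\times\p^1(\C)\to V\qtq{with}\Phi(a,b,0)=a,\quad\Phi(a,b,\infty)=b.
$$
We view $W,W'\subset V$ as open subsets of $\C^d$.

The involution $\sigma$ acts freely on $B(\C)\setminus K^\circ$. Lift a fine triangulation of the quotient, and denote the open triangles by $T_j$ and $\sigma T_j$. We may assume that $u(\overline{T_j})\subset W_j$ for a triple $(W_j,W'_j,\Phi_j)$ as above. Let $E$ be the union of $K$ and all the edges. Let $B'$ be obtained from $B(\C)$ by removing, invariantly, one point from each triangle.

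Then $B'\setminus E$ has no relatively compact component in the open Riemann surface $B'$. By the Mergelyan--Bishop theorem \cite{Bis}, every continuous function on $E$ that is holomorphic in the interior is a uniform limit of holomorphic functions on $B'$. So we can approximate $\tilde u|_E$ by a holomorphic map $h\colon B'\to\C^m$. Since $\cO(B')\to\cO_D$ is onto, a small correction gives $h|_D=\tilde u|_D$. Averaging makes $h$ equivariant. If the approximation is good enough, then
$$
h(E)\subset O,\qquad qh(E\setminus K^\circ)\subset V\qtq{and} qh(\partial T_j)\subset W_j.
$$

Identify $T_j$ conformally with a disc $(|z|<r_5)$. After rescaling $z$, there are radii $r_0<r_1<r_2<1<r_3<r_4<r_5$, depending on $j$, such that $qh$ is defined on $(r_0<|z|<r_5)$ and maps it into $W_j$. Set
$$
\begin{array}{ll}
A_j:=(r_1<|z|<r_4), & \Delta_j:=(|z|<r_2),\\
A_j^+:=(r_3<|z|<r_4),\quad & A_j^-:=(r_1<|z|<r_2).
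\end{array}
$$
Let $B_0\subset B(\C)$ be the complement of the discs $(|z|\leq r_3)$ and their conjugates. Then $B(\C)$ is covered by $B_0$, the $A_j$, the $\Delta_j$ and their conjugates. Up to conjugation, the only overlaps are $B_0\cap A_j=A_j^+$ and $A_j\cap\Delta_j=A_j^-$.

\medskip
{\it Step 3: The gluing equations.} Write $H^\infty$ for the Banach space of bounded holomorphic maps. Our unknowns are
$$
\xi\in H^\infty(B_0,\C^m),\qquad a_j,b_j\in H^\infty(A_j,\C^d),\qquad c_j\in H^\infty(\Delta_j,\C^d),
$$
where $\xi$ is equivariant and vanishes on $D$. For parameters $t_j^\pm\in H^\infty(A_j^\pm,\C)$, consider the equations
$$
\begin{array}{rcll}
q(h+\xi)-\Phi_j(a_j,b_j,t_j^+)&=&0&\mbox{on } A_j^+,\\
c_j-\Phi_j(a_j,b_j,1/t_j^-)&=&0&\mbox{on } A_j^-.
\end{array}
\eqno{(*)}
$$
Fix points $y_j\in W'_j$. For $t_j^\pm=0$ we have the solution $\xi=0$, $a_j=qh$, $b_j=c_j=y_j$. Near it, the left-hand sides define a $C^1$ map $\Psi$ to $\prod_{j,\pm} H^\infty(A_j^\pm,\C^d)$, because all arguments stay in compact subsets of the domains of fixed holomorphic maps. At this solution, the derivative of $\Psi$ with respect to the unknowns is
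$$
(\xi,\dot a_j,\dot b_j,\dot c_j)\mapsto\bigl(dq_h(\xi)-\dot a_j,\ \dot c_j-\dot b_j\bigr).
$$

We claim that it is onto. For the second component this is the Laurent decomposition. For the first, take $\eta_j\in H^\infty(A_j^+,\C^d)$. The surjection $dq_h$ has a holomorphic right inverse over $(r_0<|z|<r_5)$, so $\eta_j=dq_h(\tilde\eta_j)$ with $\tilde\eta_j$ bounded. Now solve an additive Cousin problem for $\cO(-D)^m$ on the open Riemann surface obtained by removing all the discs $(|z|\leq r_0)$ and their conjugates, and average. We get $\tilde\eta_j=\xi-\xi_j$ on $A_j^+$, where $\xi$ is holomorphic and equivariant on $B_0$ and vanishes on $D$, and $\xi_j$ is holomorphic on $(r_0<|z|<r_4)$. This identity shows that $\xi$ is bounded near $|z|=r_3$ and that $\xi_j$ is bounded near $|z|=r_4$. Thus $\xi$ and $\dot a_j:=dq_h(\xi_j)|_{A_j}$ are bounded, proving the claim.

\medskip
{\it Step 4: Conclusion.} By Graves's theorem \cite{Gra}, a $C^1$ map of Banach spaces with surjective derivative at a point is open at that point. Apply this to $(\Psi,t_j^\pm)$. We find that $(*)$ has solutions as close as we like to the initial one, whenever the $t_j^\pm$ are small enough. Take
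$$
t_j^+=z^{-\nu}\qtq{and}t_j^-=z^{\nu}\qtq{for}\nu\gg0.
$$
Then $(*)$ says that the maps $q(h+\xi)$ on $B_0$, $\Phi_j(a_j,b_j,z^{-\nu})$ on $A_j$ and $c_j$ on $\Delta_j$ agree on the overlaps. With their conjugates they define an equivariant holomorphic map $\phi$ satisfying (1) and (2). It maps $A_j\cup\Delta_j$ into $V$. It also maps $B_0\setminus K^\circ$ into $V$, since $qh$ maps the closure of this set into $V$ and $\xi$ is small.
\end{proof}

\section{Rational curves without real points}\label{sec.curves}

The aim of this section is to prove the following.

\begin{thm}\label{cover}
Every point of $U$ lies on a very free rational curve contained in $U$.
\end{thm}

Let $V\subset U$ be the union of all very free curves contained in $U$. It is invariant, and it is open by (\ref{free}.1). Thus Proposition \ref{runge} applies to $V$. This gives a way to show that a point belongs to $V$.

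\begin{lem}\label{fill}
Let $u\colon\p^1(\C)\to U$ be a continuous map. Assume that $u^{-1}(U\setminus V)$ is finite and that $u$ is holomorphic near this set. Then the image of $u$ lies in $V$.
\end{lem}

\begin{proof}
Suppose that $x=u(b)\notin V$, and pick $b'\in u^{-1}(V)$. By (\ref{free}.2) there are points $y\in V$ arbitrarily close to $u(b')$ such that every rational curve through $x$ and $y$ is very free. Change $u$ near $b'$, within $V$, so that it is constant equal to $y$ on a neighborhood of $b'$.

View $\p^1_{\C}$ as a curve over $\R$; its complex points form two conjugate spheres. Apply Proposition \ref{runge}, where on the first sphere $K$ is a small compact neighborhood of $u^{-1}(U\setminus V)\cup\{b'\}$ and $D=b+b'$. We get a rational curve in $U$ through $x$ and $y$. Hence $x\in V$, a contradiction.
\end{proof}

To get started we need one very free curve in $U$. On Del Pezzo surfaces we find it near the singular members of a pencil.

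\begin{say}[Elliptic pencils]\label{pencil}
Let $S$ be as in (\ref{comes}.3--4). In degree 1, the pencil $|-K_S|$ has one base point, which is real. In degree 2, $S$ is a double plane $y^2=F$ branched along a smooth quartic. We take the preimages of the lines through a general point of $\rp$ at which $F<0$. This pencil has a conjugate pair of base points and no cuspidal members.

In both cases, blowing up the base points gives a genus 1 fibration $p\colon\tilde S\to\p^1$ with reduced, irreducible fibers, such that $\chi(\tilde S(\C))=12$ and $\chi(\tilde S(\R))=8$. We use the standard count of singular fibers, cf.\ \cite{DK}. The real locus of a real fiber has Euler characteristic $1$ if it has an acnode, $-1$ if it has a crunode and $0$ otherwise. Suppose that all singular fibers are real, with $n_1$ acnodes, $n_2$ crunodes and $n_3$ cusps. Then $n_1+n_2+2n_3=12$ and $n_1-n_2=8$, so $n_2+n_3=2$. Thus one of the following holds.
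\begin{enumerate}
\item There is a conjugate pair of non-real singular fibers.
\item There are two real fibers, each with a crunode or a cusp.
\end{enumerate}
\end{say}

\begin{lem}\label{deg2}
Let $S$ be a Del Pezzo surface and $|C|$ a linear system on $S_{\C}$ with $(-K_S\cdot C)=2$ and $(C^2)>0$. Assume that uncountably many members lie in $U$ and have only rational components. Then $U$ contains a very free curve.
\end{lem}

\begin{proof}
By (\ref{free}.2), two of these members $C_1\neq C_2$ have a free component. A free curve has anticanonical degree at least 2, so the $C_i$ are reduced and irreducible. On their normalizations $T_S$ pulls back to $\cO(2)\oplus\cO$. Hence the normalizations are immersions with trivial normal bundle.

Deforming the first one gives a local biholomorphism $\p^1\times\Delta\to U$, where $\Delta$ is a small disc. Since $(C_1\cdot C_2)>0$, some branch of $C_2$ lifts to a smooth germ that meets $\p^1\times\{0\}$ and is not contained in it. This germ meets $\p^1\times\{\tau\}$ transversally for small $\tau\neq0$. Gluing $\p^1\times\{\tau\}$ to the normalization of $C_2$ at such a point gives an unramified map from a nodal curve to $U$. By (\ref{free}.3) it deforms to an immersion $\p^1\to U$. The normal bundle has degree 2, so this curve is very free.
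\end{proof}

\begin{prop}\label{seed}
If $S$ is one of the surfaces (\ref{comes}.1--4), then $U$ contains a very free curve $R$ such that $R+\sigma R$ is ample.
\end{prop}

\begin{proof}
Ampleness is automatic when the Picard number is 1. For (\ref{comes}.1), take a smooth conic, resp.\ a smooth plane section, without real points.

\medskip
{\it Conic bundles.} Choose a coordinate $z$ on the base in which $\p^1(\R)$ is the unit circle $\Gamma$. The map $p\colon U\cap p^{-1}(\Gamma)\to\Gamma$ is a submersion. Set $d=1$ if $p$ has singular fibers and $d=2$ otherwise. We claim that there is a continuous $\gamma\colon\Gamma\to U$ with $p(\gamma(z))=z^d$.

If $p$ is smooth, then $U\cap p^{-1}(\Gamma)$ is a bundle whose fiber is two open discs, and the claim is clear. Otherwise $p$ has the local form $\pm(z_1^2+z_2^2)$ at each critical point. So $p(S(\R))$ is a union of disjoint closed intervals whose ends are the critical values. Over the interior of an interval we have two conjugate families of discs. Near each end choose a local section with values in $U$. After conjugating one of them if needed, they lie in the same family and can be joined. Between the intervals the fibers are connected and lie in $U$, so the sections can be joined there too.

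Over $\C$, contract in each singular fiber the component that $\gamma$ misses. We get a $\p^1$-bundle in which the image of $\gamma$ is disjoint from the compact image of $S(\R)$. Trivialize it over $\C\supset\Gamma$ and write $\gamma(z)=(z^d,y(z))$. After a small perturbation and a change of the fiber coordinate, $y$ is a Laurent polynomial. Adding $\epsilon z^N$ with $N\gg0$, we obtain maps $f\colon\p^1\to U$ of arbitrarily large degree with $pf(z)=z^d$.

Let $R=f_*[\p^1]$ and let $F$ be a fiber of $p$. Then $R+\sigma R\equiv -dK_S+mF$ with $m$ arbitrarily large. So $R+\sigma R$ is ample and $(-K_S\cdot R)>4$ for $N\gg0$. If $d=1$, then $R$ is a smooth curve with $(R^2)>0$. If $d=2$, then $f^*T_S$ is an extension of $\cO(4)$ by a line bundle of positive degree. In both cases $f$ is very free.

\medskip
{\it Degree 2.} It is enough to find one tangent line of the quartic that misses the compact set $(F\geq0)\subset\rp$. Indeed, nearby tangent lines then miss it too, and Lemma \ref{deg2} applies to their preimages.

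A non-real line has exactly one real point. In case (\ref{pencil}.1) we have a non-real tangent line whose real point is the center of the pencil, and we are done. Otherwise some member has a crunode. In suitable real affine coordinates the corresponding line is $t=0$ and, near the origin,
$$
F=(\mbox{positive unit})\cdot\bigl(\psi(x)-t\bigr)/c\qtq{where}\psi(x)=cx^2+\cdots,\quad c\neq0.
$$
The tangent line at $x=i\epsilon$ is $t=\psi(i\epsilon)+\psi'(i\epsilon)(x-i\epsilon)$. At its real point $x=O(\epsilon^2)$ and $t=c\epsilon^2+O(\epsilon^3)$. Thus $F<0$ there for small $\epsilon>0$.

\medskip
{\it Degree 1.} Here $S$ has an equation $y^2=F(u,v,x)$ in $\p(1,1,2,3)$, where $F$ is a monic cubic in $x$. Choose $u,v$ so that the two singular members given by (\ref{pencil}.1--2) are $(u=0)$ and $(v=0)$. Thus $u,v$ are conjugate linear forms in the first case and real ones in the second. After adding a real quadratic form to $x$, both singular points lie on $(x=0)$.

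Use the charts $(t_1,x_1)=(u/v,x/v^2)$ and $(t_2,x_2)=(v/u,x/u^2)$, and let $\{j,l\}=\{1,2\}$. Since $S$ is smooth, near the origin of the $j$th chart the curve $(F=0)$ is a graph
$$
t_j=\psi_j(x_j)=c_jx_j^{k_j}+\cdots,\qquad c_j\neq0,
$$
with $k_j=2$ for a node and $k_j=3$ for a cusp. Consider the members of $|-2K_S|$ given by
$$
x=Q(u,v):=\beta_2u^2+\lambda uv+\beta_1v^2.
$$
They avoid the base point $(u=v=0)$. In the $j$th chart the equation is $x_j=\beta_j+\lambda t_j+\beta_lt_j^2$. This graph is tangent to $(F=0)$ at $x_j=s_j\neq0$ provided that
$$
\beta_j=s_j-\frac{\psi_j}{\psi_j'}+\beta_l\psi_j^2\qtq{and}
\frac1\lambda=\frac{\psi_j'}{1-2\beta_l\psi_j\psi_j'},
$$
where $\psi_j,\psi_j'$ are evaluated at $s_j$. The first equations, for $j=1,2$, determine $\beta_1,\beta_2$ as holomorphic functions of $(s_1,s_2)$ near the origin, with
$$
\beta_j=(1-1/k_j)s_j+O(s_j^2).
$$
The second equations then read $1/\lambda=k_jc_j\zeta_j^{k_j-1}$, where $\zeta_j$ is $s_j$ times a holomorphic function equal to 1 at the origin. Note that $(\zeta_1,\zeta_2)$ are local coordinates. For small $\epsilon>0$ choose them so that
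$$
k_jc_j\zeta_j^{k_j-1}=i\epsilon\qquad(j=1,2).
$$
At a real cusp we take the root with $\re\zeta_j>0$. We get distinct curves $C_\epsilon$, with $\lambda=-i/\epsilon$. The sextic $F(u,v,Q)$ has two different multiple roots, so the components of $C_\epsilon$ are rational. By Lemma \ref{deg2} it remains to check that $C_\epsilon$ has no real points.

In case (\ref{pencil}.1) a real point has $v=\bar u\neq0$ and $x\in\R$. This is impossible since $\im Q=\bigl(-1/\epsilon+O(1)\bigr)|u|^2\neq0$.

In case (\ref{pencil}.2) a real point has $|t_j|\leq1$ for some $j$. Drop the index $j$ from $t,x,k,c,\psi,\zeta$. The real and imaginary parts of the equation are
$$
x=\re\beta_j+t^2\re\beta_l\qtq{and}0=\im\beta_j-t/\epsilon+t^2\im\beta_l.
$$
Since $\epsilon=k|c||\zeta|^{k-1}$, we get, as $\epsilon\to0$,
$$
x=(1-1/k)\re\zeta+o(|\zeta|)\qtq{and}t=(1-1/k)\,\epsilon\im\zeta+o(|\zeta|^k).
$$
The singular member is $y^2=x^3+\alpha x^2$ with $\alpha\geq 0$, so near the origin $F$ has the same sign as
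$$
\bigl(\psi(x)-t\bigr)/c=x^k-t/c+o(|\zeta|^k).
$$
If $k=2$, then $\zeta=i\epsilon/2c$ and this equals $-|\zeta|^2+o(|\zeta|^2)$. If $k=3$, write $\zeta=a+ib$. Then $a=|b|>0$ and $\epsilon=6cab$, and we get $\bigl(\frac8{27}-4\bigr)a^3+o(a^3)$. In both cases $F<0$, so $y$ is not real.
\end{proof}

\begin{say}[Proof of Theorem \ref{cover}]
Assume first that $S$ is one of the surfaces (\ref{comes}.1--4). We use a Hartogs-type argument. With $R$ as in Proposition \ref{seed}, $Y:=S\setminus(R\cup\sigma R)$ is a real affine surface. Embed it in $\mathbb A^m$ over $\R$. The set $N:=S(\C)\setminus V$ is a compact subset of $Y(\C)$ and contains $S(\R)=Y(\C)\cap\R^m$. Suppose that $N\neq S(\R)$.

The function $\rho=|\im z|^2$ is strictly plurisubharmonic and $\max_N\rho>\max_{S(\R)}\rho$. These properties persist, near $N$, under $C^2$-small perturbations. First make $\rho$ a Morse function on $Y(\C)$. Then compose it with a diffeomorphism close to the identity, so that no critical point lies on the nowhere dense set $\partial N$.

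Let $x$ be a maximum point of $\rho|_N$. Then $x\in U$, and $x\in\partial N$ by the maximum principle. Hence $d\rho(x)\neq0$. Taking the Levi polynomial as a coordinate, we find holomorphic coordinates centered at $x$ in which
$$
\rho-\rho(x)=\re z_2+(\mbox{positive definite Hermitian form})+o(|z|^2).
$$
Thus, for small $r$, the solid cylinder $(|z_1|\leq r,\ z_2\in[0,r])$ meets $N$ only at $x$. Its boundary is a 2-sphere in $U$ which is a holomorphic disc near $x$. Lemma \ref{fill} gives $x\in V$, a contradiction.

It remains to pass from a surface $S_1$ to its blow-up $S$ at a real point or a conjugate pair. Let $E$ be the exceptional divisor. By (\ref{free}.1), very free curves in $U(S_1)$ can be moved off the center, so $U\setminus E\subset V$. A point $x\in E\cap U$ corresponds to a tangent vector $v$ at the center. In local coordinates, the disc $z\mapsto zv$ lifts to a disc that meets $E$ only at $x$.

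If the center is not real, the boundary of this disc is contractible in a punctured ball, and Lemma \ref{fill} applies. If the center is real, use real coordinates; then $v$ spans a non-real line. The maps $z\mapsto\im(zv)$ and $z\mapsto\im(z\bar v)$ are isomorphisms $\C\to\R^2$ of opposite orientations. So the boundaries of the discs $zv$ and $z\bar v$ are inverse generators of $\pi_1(\mbox{ball}\setminus\R^2)=\Z$. Joining them by an annulus in $\mbox{ball}\setminus\R^2$ gives a sphere to which Lemma \ref{fill} applies.\qed
\end{say}

\section{Topology of the complement of the real locus}\label{sec.top}

In this section we prove Theorem \ref{pi1}. Similar groups were computed for certain real elliptic surfaces in \cite{FKV}. Set $G:=\pi_1(U)$ and $\hat G:=\pi_1(U/\sigma)$. Thus $G$ has index 2 in $\hat G$.

\begin{say}[Meridians]\label{merid}
A {\it meridian} is the boundary of a small disc transversal to $S(\R)$. Since $S(\C)$ is simply connected, $G$ is normally generated by the meridians. We record three further facts.

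(\ref{merid}.1) Let $M$ be a component of $S(\R)$. Multiplication by $i$ identifies its unit tangent bundle $T_1M$ with the boundary of a tubular neighborhood of $M$. We get a map $T_1M\to U$ that sends the fibers to meridians. The image of the tangent lift of an oriented, immersed circle is called its {\it push-off.} If the circle is the boundary of a holomorphic curve, the push-off is homotopic to a nearby parallel circle on that curve.

Since $\pi_1(T_1\sph)=\Z/2$, a meridian of a sphere has order at most 2. The group $\pi_1(T_1\rp)=\Z/4$ is generated by any lift of a non-contractible loop, and the square of a generator is the fiber.

(\ref{merid}.2) Blowing up a conjugate pair does not change $G$. Blowing up a real point of $M$ adds to $U$ the two discs $E(\C)\setminus E(\R)$, where $E$ is the exceptional curve. A small loop around either disc is a meridian of $M$. So $G$ is replaced by its quotient by the normal subgroup generated by this meridian.

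(\ref{merid}.3) Assume that $G$ is abelian. Since $\sigma$ acts on a meridian as a half-turn, it acts trivially on $G$. Thus $G$ is central of index 2 in $\hat G$, and $\hat G$ is abelian. Half of a meridian $\mu$ is an element $\eta\in\hat G\setminus G$ with $2\eta=\mu$. For two meridians we get $\mu-\mu'=2(\eta-\eta')\in2G$.
\end{say}

\begin{say}[The plane and the sphere]\label{top.1}
For $S=\p^2$, send $[a+ib]\in U$ to the oriented plane spanned by $a,b\in\R^3$. For the quadric, $S(\C)=\p^1\times\p^1$ with $\sigma(z_1,z_2)=(\bar z_2,\bar z_1)$, and we use the first projection. In both cases $U$ is a bundle over $\sph$ with contractible fibers, so $G$ is trivial.
\end{say}

\begin{say}[Cutting along the real fibers]\label{cut}
Let $p\colon S\to\p^1$ be either a conic bundle as in (\ref{comes}.2) or one of the fibrations $\tilde S\to\p^1$ of (\ref{pencil}). The singular points of the real fibers are real. Hence $U_0:=U\cap p^{-1}(\p^1(\R))$ is a smooth hypersurface. It cuts $U$ into the preimages $U_\pm$ of the two half-planes. The maps from $U_\pm$ to the half-planes are proper with connected, reduced fibers, so $\pi_1(U_\pm)$ is a quotient of the fundamental group of a smooth fiber.

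The map $U_0/\sigma\to\p^1(\R)$ is an open surjection with connected fibers, so $U_0/\sigma$ is connected. Suppose that some real fiber has an acnode, lying on a component $M$ of $S(\R)$. Locally $p=z_1^2+z_2^2$, and $U_0$ contains the circle $(i\epsilon\cos\theta,i\epsilon\sin\theta)$. This circle is invariant, so $U_0$ is connected. It is also a meridian of $M$.

If $U_0$ is connected, then by van Kampen's theorem $G$ is generated by the images of $\pi_1(U_+)$ and $\pi_1(U_-)$. Both images contain that of $\pi_1(U_0)$.
\end{say}

\begin{say}[Conic bundles]\label{top.2}
Here $U_\pm$ are simply connected. If there is a singular fiber, then $U_0$ is connected and $G$ is trivial. Otherwise $U_0$ is a bundle over the circle whose fiber is two discs. The monodromy exchanges the discs if $S(\R)$ is a Klein bottle, and again $G$ is trivial. If $S(\R)$ is a torus, then $U_0$ has two components and $G=\Z$. A meridian crosses each component once, so it is a generator.
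\end{say}

\begin{say}[Del Pezzo surfaces]\label{top.3}
Let $S$ be as in (\ref{comes}.3--4). On each of the 4 spheres, $p$ lifts to a real-valued function. A maximum of this function is neither a crunode nor a cusp, so it is an acnode. By (\ref{cut}), $\pi_1(U(\tilde S))$ is generated by two abelian subgroups, and each sphere has a meridian that lies in both. These meridians are therefore central.

In degree 2 we have $G=\pi_1(U(\tilde S))$. Thus $G$ is abelian and $2G=0$. By (\ref{merid}.3) all meridians are equal, so $|G|\leq2$. For a divisor class $A$ on $S_{\C}$, the class $A+\bar A$ is proportional to $K_S$, hence equal to $(A\cdot K_S)K_S$. So
$$
(A\cdot\bar A)=(A\cdot K_S)^2-(A^2)\equiv0\pmod2.
$$
By Arnold's lemma \cite{Arn}, $(A\cdot\bar A)\equiv(A\cdot S(\R))\pmod2$. Hence $S(\R)$ is zero in $H_2(S(\C),\Z/2)$. The linking number with $S(\R)$ then defines a surjection $G\to\Z/2$, and so $G=\Z/2$.

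In degree 1 we first show that a meridian of $\rp$ is trivial in $G$. Take $C\in|-K_S|$ with an acnode on a sphere. Its other real points form a circle $\gamma$ through the base point. This circle meets the real locus of a smooth real member of the pencil transversally in one point. So $\gamma$ is a non-contractible loop in $\rp$. Half of the normalization of $C$ is a disc with boundary $\gamma$, whose interior meets $S(\R)$ only at the acnode, transversally. Thus the push-off of $\gamma$ is freely homotopic in $U$ to a meridian of a sphere. By (\ref{merid}.1), its square is both trivial and a meridian of $\rp$.

Now (\ref{merid}.2) gives $G=\pi_1(U(\tilde S))$. As before, $G$ is abelian, $2G=0$ and all meridians are equal. One of them is trivial, so $G$ is trivial.
\end{say}

Theorem \ref{pi1} now holds for the surfaces (\ref{comes}.1--4). By (\ref{merid}.2), non-real blow-ups preserve $G$ and the first real blow-up kills it. A real blow-up also makes $S(\R)$ non-orientable, so that $S$ is not special and $S(\R)$ is not a torus. This proves the theorem in general.\qed

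\section{Proofs of the Theorems}

\begin{say}[Proof of Theorem \ref{hprinc}]
Enlarge $K$ so that the original set lies in its interior. Let $Z_0$ consist of the non-real points of $Z$ and the real points where $du=0$. It is finite, since $u$ is not constant near any real point. By Theorem \ref{cover} we can apply Proposition \ref{runge} with $V=U$. We take a divisor $D$ that accounts for the prescribed jets and has multiplicity at least $k$ along $Z_0$, where $k$ is specified below. We get morphisms $\phi_\nu\to u$ with $Z\subset\phi_\nu^{-1}(S(\R))\subset K$.

By compactness, it is enough to show that each $b\in K$ has a neighborhood in $K$ on which $\phi_\nu^{-1}(S(\R))=Z$ for $\nu\gg0$. This is clear if $b\notin Z$. Otherwise use real local coordinates on $S$ and a coordinate $z$ centered at $b$, real if $b$ is real.

If $b$ is not real, it is an isolated zero of the real analytic map $\im u$. By the \L ojasiewicz inequality, $|\im u|\geq c|z|^\ell$ for some $c,\ell>0$. If $k>\ell$, then $|\phi_\nu-u|\leq\epsilon_\nu|z|^\ell$ with $\epsilon_\nu\to0$, by the Schwarz lemma. So $\im\phi_\nu$ has no other zero near $b$.

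If $b$ is real, attach to an equivariant holomorphic map $h$ the real analytic map
$$
h^\flat(z):=\frac{\im h(z)}{\im z}=\int_0^1\re h'(\re z+i\tau\im z)\,d\tau.
$$
It equals $h'$ on the real axis. If $u'(0)\neq0$, then $\phi_\nu^\flat$ has no zero near $b$ for $\nu\gg0$. Otherwise $b\in Z_0$ is an isolated zero of $u^\flat$, so $|u^\flat|\geq c|z|^\ell$ for some $c,\ell>0$. If $k>\ell+1$, then $|\phi_\nu^\flat-u^\flat|\leq\epsilon_\nu|z|^\ell$, and we conclude as before. The finitely many exponents $\ell$ depend only on $u$, so $k$ can be chosen in advance.\qed
\end{say}

\begin{say}[Proof of Theorem \ref{genus}]
The number $w(f)$ is unchanged by small perturbations, so we may assume that $f$ is real analytic. Its holomorphic extension to a thin collar of $B(\R)$ meets $S(\R)$ only along $B(\R)$. Choose $n$ conjugate pairs of small discs in $B(\C)$ away from the collar. Map the $j$th pair to conjugate holomorphic discs through $x_j$ that are transversal to $S(\R)$. Denote the resulting partial map by $u$, and let $\tilde\Sigma$ be the closure of the complement of the collar and the discs.

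Suppose that $u$ extends to a continuous, equivariant map $\tilde\Sigma\to U$, for some choice of the discs through the $x_j$. Then Theorem \ref{hprinc}, with 1-jets prescribed at the centers, gives the required morphisms. Conversely, such a morphism provides an extension for an immersion close to $f$. So we only need to decide when an extension exists.

The surface $\Sigma:=\tilde\Sigma/\sigma$ is connected and has $s+n$ boundary circles $\partial_j$. Its orientation cover is $\tilde\Sigma$, and this cover is trivial over each $\partial_j$. If $B$ is dividing, then $\Sigma$ is orientable and $g+1-s$ is even. Otherwise $\Sigma$ has $k:=g+1-s\geq1$ cross-caps.

By Theorem \ref{pi1} and (\ref{merid}.3), $G$ is generated by a meridian $\mu$, and $\hat G$ is generated by an element $\eta$ with $2\eta=\mu$. An extension of $u$ gives a homomorphism
$$
H_1(\Sigma,\Z)\to\hat G
$$
that lifts the orientation character and has the values determined by $u$ on the $\partial_j$. Conversely, since $\Sigma$ retracts to a graph, any such homomorphism comes from a map $\Sigma\to U/\sigma$. This map lifts to an equivariant map $\tilde\Sigma\to U$, which is homotopic to $u$ on each boundary circle. Inserting these homotopies, in conjugate pairs, gives an extension of $u$.

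If $G$ is trivial, the orientation character itself is the required homomorphism. In the other two cases we compute the boundary values. Each of the $n$ discs gives $\pm\mu$, and we can choose the sign by exchanging the two conjugate branches. The other boundary circles give the push-offs of the components of $f$.

If $S$ is special, then $\pi_1(T_1\sph)\to G$ is an isomorphism for each sphere, so the push-offs add up to $w(f)\mu$. If $S(\R)$ is a torus, then $S$ is a $\p^1$-bundle blown up at non-real points. A real section and a real fiber give smooth rational curves on $S$, whose real loci are embedded circles that generate $H_1(S(\R),\Z)$. They have rotation number 0, and their push-offs bound discs in $U$. Hence $\pi_1(T_1S(\R))\to G$ is the rotation number, up to sign. Again the push-offs add up to $\pm w(f)\mu$.

If $B$ is dividing, the only relation in $H_1(\Sigma,\Z)$ is $\sum\partial_j=0$. The condition is thus
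$$
(w(f)\pm1\pm\cdots\pm1)\,\mu=0
$$
for some choice of the $n$ signs. For $G=\Z/2$ this says that $n\equiv w(f)\pmod 2$. For $G=\Z$ it also requires $n\geq|w(f)|$.

If $B$ is not dividing, the relation is $2(a_1+\cdots+a_k)+\sum\pm\partial_j=0$, where the cross-caps $a_i$ must be sent to odd multiples of $\eta$. Then $2(a_1+\cdots+a_k)$ can be sent to $N\mu$ exactly when $N\equiv k\pmod2$. So the condition is $n\equiv w(f)+k\pmod2$.\qed
\end{say}

\begin{say}[Proof of Theorem \ref{main}]
Clearly (1) implies (2). For the rest, apply Theorem \ref{genus} with $B=\p^1$, $n=0$ and $f$ an embedding with image $L$. By (\ref{w.not}), its conditions hold exactly when (3) does.

If $C$ is real-smooth and rational, its normalization sends non-real points to non-real points. So the conditions hold for $C(\R)$, and (2) implies (3).

If (3) holds, we get morphisms $\phi\colon\p^1\to S$ close to $f$ with $\phi^{-1}(S(\R))=\p^1(\R)$. Being close to $f$, they embed $\p^1(\R)$. Thus each real point of $C:=\phi(\p^1)$ has a single preimage, at which $\phi$ is unramified. Hence $\phi$ is birational onto $C$, the curve $C$ is real-smooth and $C(\R)=\phi(\p^1(\R))$.\qed
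\end{say}

Theorem \ref{selfint} is independent of the previous sections. For the upper bound we adapt Arnold's method \cite{Arn} of completing a region of the real locus to a cycle.

\begin{prop}\label{ineq}
Let $C\subset S$ be a smooth real rational curve such that $L=C(\R)$ is a two-sided circle. Cut $S(\R)$ along $L$, and let $M$ be an oriented component of the result whose boundary is nonempty and maps to $L$ with degree $k$. Then
$$
k^2(C^2)\leq4\chi(M).
$$
\end{prop}

\begin{proof}
Let $C^\pm$ be the halves of $C(\C)$ with their complex orientations, labeled so that $\partial C^\pm=\mp L$. Then
$$
A:=2M+k(C^+-C^-)
$$
is a cycle. Since $\sigma_*C^\pm=-C^\mp$, it is invariant under $\sigma_*$. The class of a real ample divisor is anti-invariant, hence orthogonal to $A$. The intersection form of $S(\C)$ has only one positive square, so $(A^2)\leq0$. It remains to show that $(A^2)=k^2(C^2)-4\chi(M)$.

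Since $L$ is two-sided, $\cO_S(C)$ has a smooth, equivariant trivialization near $L$. In it the equation of $C$ becomes an equivariant function $h$, and $\im h$ vanishes on $C\cup S(\R)$. Choose a vector field $\xi$ on $S(\C)$ that satisfies $\xi(\im h)>0$ near $L$ and is otherwise general. Move $A$ slightly along $\xi$. Near $L$ the new cycle is disjoint from $A$. Away from $L$, the intersections come from the zeros of the normal components of $\xi$ along $C$ and along $M$.

The zeros on $C$ contribute $k^2(C^2)$. Along $M$ the normal component is $i\tau$, where $\tau$ is a tangent field transversal to $\partial M$. The total index of $\tau$ is $\chi(M)$. Multiplication by $i$ identifies the tangent and normal bundles of $M$ with opposite orientations. So these zeros contribute $-4\chi(M)$.
\end{proof}

Next we show that the bound is sharp for $k=1$. The real picture is the one used in \cite[Sec.4]{KM}. Our parametrization is chosen so that the non-real singular points lower $(C^2)$ as little as possible.

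\begin{exmp}\label{sharp}
Fix $g\geq1$. We view a trigonometric polynomial in $\theta$ of degree $\leq g$ as a form of degree $2g$ on the line $\p^1$ with coordinate $e^{i\theta}$. Set $P:=(2+\cos\theta)^g$ and consider the linear map
$$
Q\mapsto Q(\theta)P(\theta+\pi)-Q(\theta+\pi)P(\theta).
$$
Its source is the $(2g+1)$-dimensional space of real trigonometric polynomials of degree $\leq g$. Its target is the $2g$-dimensional space of those with only odd frequencies $\leq 2g-1$. Since $P(\theta)$ and $P(\theta+\pi)$ are coprime, the kernel is $\R P$ and the map is onto. Choose $Q$ with image $\sin\bigl((2g-1)\theta+\pi/4\bigr)$. This function does not vanish where $\cos\theta=-2$, so $P$ and $Q$ are coprime.

For small $\epsilon>0$ put $P_\pm:=P\pm i\epsilon Q$. Map $\p^1$ to the sphere $x^2+y^2+t^2=1$ by
$$
(x+iy:x-iy:t:1)=\bigl(P_+^2\sin2\theta:P_-^2\sin2\theta:P_+P_-\cos2\theta:P_+P_-\bigr),
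$$
and let $C_0$ be the image. A real point of the quadric has $t=\cos2\theta\in[-1,1]$, so all its preimages are real.

For real $\theta$ the map is the immersion $x+iy=e^{i\alpha(\theta)}\sin2\theta$, $t=\cos2\theta$, where $\alpha=2\arctan(\epsilon Q/P)$ is small. Two different parameters have the same image exactly when they differ by $\pi$ and either $\sin2\theta=0$ or $\alpha(\theta)=\alpha(\theta+\pi)$. The first condition gives the 2 poles. By the choice of $Q$, the second has $2g-1$ simple solutions modulo $\pi$, none of them at the poles. All these crossings are transversal. So the map is birational onto $C_0$, and the real singular points of $C_0$ are $2g+1$ crunodes.

Resolve $C_0$ by repeatedly blowing up its singular points. We get a smooth rational curve $C$ on a surface $S$ that is rational over $\R$. The only real centers are the crunodes. The curve $C_0(\R)$ is $C^1$-close to a great circle traversed twice, so its complement consists of two large discs and $2g+1$ bigons. Each real blow-up joins opposite corners by twisted bands. The bigons become a M\"obius band. The two discs become an orientable surface with one boundary circle and Euler characteristic $1-2g$. Thus
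$$
(S(\R),C(\R))\sim\rp\#(\sph,\li)\#g\trs.
$$

The four forms above have degree $4g+4$ and no common zero. So $C_0$ has bidegree $(2g+2,2g+2)$, anticanonical degree $8g+8$ and arithmetic genus $(2g+1)^2$. Let $m_j\geq2$ be the multiplicities at the complex points that we blow up. The zeros of $P_-$ and $P_+$ map to $(1{:}0{:}0{:}0)$ and $(0{:}1{:}0{:}0)$, so both points have multiplicity at least $2g$. Therefore
$$
\sum m_j=\sum m_j(m_j-1)-\sum m_j(m_j-2)\leq2(2g+1)^2-4g(2g-2)=16g+2.
$$
By adjunction, $(C^2)=8g+8-\sum m_j-2\geq4-8g$. Proposition \ref{ineq} gives the opposite inequality, so $(C^2)=4-8g$.
\end{exmp}

\begin{say}[Proof of Theorem \ref{selfint}]
The number $(C^2)$ is even exactly when $C(\R)$ is two-sided. This gives the congruences.

For the upper bounds we use Proposition \ref{ineq}. In the third line of the table, $k=\pm1$ and $\chi(M)=1-2g$, so $(C^2)\leq4-8g$. In the second line, cutting along the curve gives an orientable $M$ with $\chi(M)=-2g$. Here $k=\pm2$, since $S(\R)$ is not orientable, so $(C^2)\leq-2g$. Blowing up a point of $C(\R)$ turns the first line into the second \cite[Sec.3]{KM} and lowers $(C^2)$ by 1. So $(C^2)\leq1-2g$ in the first line.

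As in \cite[Sec.3]{KM}, the first two bounds are attained by a line in $\p^2$ on which we blow up $2g$, resp.\ $2g+1$, real points. The third is attained by Example \ref{sharp}, after blowing up $r-1$ points inside the M\"obius band. Finally, blowing up a conjugate pair on $C$ lowers $(C^2)$ by 2 and keeps the topological type.\qed
\end{say}

\section{Related approximation problems}

\begin{say}[Arbitrary smooth maps]
Assume that $S$ is not special and $S(\R)$ is not a torus. Immersions are dense in $C^\infty(B(\R),S(\R))$. So by Theorem \ref{genus}, every smooth map $B(\R)\to S(\R)$ is a limit of morphisms that send non-real points to non-real points. If the map is an embedding, their images are real-smooth. Thus any $s$ disjoint circles in $S(\R)$ can be approximated by real-smooth curves whose normalization is a prescribed curve $B$ with $s$ real components.
\end{say}

\begin{say}[Degrees and self-intersection numbers]
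Proposition \ref{ineq} holds for every geometrically rational surface, but we proved its sharpness only for rational ones. We have not determined the largest self-intersection number of a smooth rational curve in a given isotopy class on the non-real blow-ups of a non-rational surface. Nor does the proof of Theorem \ref{main} tell which divisor classes contain the approximating curves.
\end{say}

\end{document}
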